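\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eL}{\mathbb{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\La}[1]{\Lambda\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Motivic local density and Lipschitz equisingularity]{Motivic local density, topological zeta functions and Lipschitz equisingularity}
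\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euler characteristic of the motivic local density of a complex algebraic germ depends only on its outer bi-Lipschitz type. There is no restriction on the dimension or on the singularities, and the homeomorphism need not be definable. The classical density, which is the multiplicity, does not have this property. The same theorem shows that the topological zeta function of Denef and Loeser, which is not a topological invariant, is invariant under bi-Lipschitz contact equivalence. As an application, we show that the Euler characteristic of the motivic density is constant along Lipschitz strata, whereas it can jump in a Whitney equisingular family.
\end{abstract}

\maketitle

\section{Introduction}

The local density of a $d$-dimensional set at a point compares its volume in a small ball with the volume of a flat $d$-dimensional ball of the same radius. For complex analytic sets, Lelong \cite{Lel} proved that it exists, Thie \cite{Thie} computed it on the tangent cone, and Draper \cite{Dra} identified it with the multiplicity. Kurdyka and Raby \cite{KR} treated real subanalytic sets. Much of the interest of the density comes from equisingularity. It is constant along complex Whitney strata, by a theorem of Hironaka \cite{Hir}, and continuous along real Verdier strata, by a theorem of Comte \cite{Com}. It is less well suited to metric equivalence: Birbrair, Fernandes, Sampaio and Verbitsky \cite{BFSV} found bi-Lipschitz homeomorphic complex germs with different multiplicities.

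Cluckers, Comte and Loeser \cite{CCL} defined a $p$-adic density, and Forey \cite{For} a motivic one. Let $X\subseteq\Cc^n$ be a reduced affine variety of pure dimension $d\geq1$, let $p\in X$, and let $\mu_d$ be the $d$-dimensional motivic measure \cite{DL99,CL}. The normalized volumes
\[
\theta_m=\frac{\mu_d\bigl(\{y\in X(\Cc((t)))\mid \ord(y-p)=m\}\bigr)}{(1-\eL^{-d})\eL^{-md}}
\]
converge along the residue classes modulo some integer. The mean of the limits is the motivic local density $\Theta_d(X,p)$. It lies in $\Qq\otimes K_0(\mathrm{Var}_\Cc)$ localized at $\eL$ and at the elements $1-\eL^{-i}$. Forey proved an analogue of Thie's formula for it. It is not the multiplicity: for a curve with branches of multiplicities $N_i$, it equals $\sum 1/N_i$. Ratajczak recently computed it for isolated singularities, first for surfaces in terms of the inner rates of Lipschitz geometry \cite{Rat1}, then in any dimension from a resolution \cite{Rat2}.

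In this paper we look for the counterpart of the theorems of Hironaka and Comte: under which notion of equisingularity is the motivic density preserved? The class itself has moduli, since it equals $[V]/[\Pp^{d-1}]$ for the cone over a smooth projective variety $V$. We therefore consider its Euler characteristic $\chi\Theta_d(X,p)\in\Qq$, that is, the value at $(1,1)$ of its Hodge--Deligne realization. We show that Whitney equisingularity does not preserve this number (Proposition \ref{whitney}), and that Lipschitz equisingularity does. All distances are induced by the ambient space.

\begin{theorem}\label{thm-density}
If the germs $(X,p)$ and $(X',p')$ are bi-Lipschitz homeomorphic, then $\chi\Theta_d(X,p)=\chi\Theta_d(X',p')$.
\end{theorem}

The density is a residue of a zeta function, and we prove that the whole zeta function is invariant. Let $\ida\subseteq\Cc[X]$ be an ideal that vanishes identically on no component of $X$, and let $|\ida|$ be the maximum of the absolute values of a finite set of generators. Let $\pi:\widetilde X\to X$ be a resolution of singularities on which $\ida$ and the Jacobian ideal become invertible and supported on a simple normal crossing divisor $\bigcup_iE_i$. Here the Jacobian ideal is defined by the image of $\pi^*\Omega^d_X\to\Omega^d_{\widetilde X}$. Let $N_i$ and $\nu_i-1$ be the orders of these two ideals along $E_i$, and let $E_I^\circ$ be the set of points that lie on $E_i$ exactly for $i\in I$. Put
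\[
Z_{X,p}(\ida;s)=\sum_I\chi\bigl(E_I^\circ\cap\pi^{-1}(p)\bigr)\prod_{i\in I}\frac1{\nu_i+N_is}\in\Qq(s).
\]
This does not depend on $\pi$. For $X=\Cc^n$, $p=0$ and $\ida=(f)$, it is the local topological zeta function $Z_{\mathrm{top},0}(f;s)$ of Denef and Loeser \cite{DL92}.

\begin{theorem}\label{thm-main}
Let $\phi:(X,p)\to(X',p')$ be a bi-Lipschitz homeomorphism of germs. Suppose that $C^{-1}|\ida|\leq|\ida'|\circ\phi\leq C|\ida|$ near $p$ for some $C>0$. Then
\[
Z_{X,p}(\ida;s)=Z_{X',p'}(\ida';s).
\]
\end{theorem}

\begin{corollary}\label{cor-zeta}
Let $f,g$ be nonzero complex polynomials in $n$ variables. If $C^{-1}|f|\leq|g\circ\phi|\leq C|f|$ for a bi-Lipschitz homeomorphism $\phi$ of $(\Cc^n,0)$, then $Z_{\mathrm{top},0}(f;s)=Z_{\mathrm{top},0}(g;s)$.
\end{corollary}

The hypothesis holds when $f$ and $g$ are bi-Lipschitz right, left-right or contact equivalent. The Lipschitz condition cannot be dropped: Artal Bartolo, Cassou-Nogu\`es, Luengo and Melle Hern\'andez \cite{ACLM} showed that $Z_{\mathrm{top},0}$ is not a topological invariant.

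The closest earlier results that we know are of two kinds. In low dimension, one can recover resolution data from the metric. This is classical for plane curves, and Neumann and Pichon \cite{NP} recover several analytic invariants of a normal surface in this way. In arbitrary dimension, the tangent cone and its relative multiplicities are known to be bi-Lipschitz invariants \cite{Sam,FS}. We know of no earlier invariance result for the zeta function or the motivic density in arbitrary dimension.

A bi-Lipschitz map does not act on resolutions or on holomorphic arcs. It does act on the balls of a suitable valued field, an idea we take from Valette \cite{Val}, and it induces homeomorphisms between the complex varieties obtained by reduction in these balls. We compute the zeta function from these reductions, using the integration theory of Hrushovski and Kazhdan \cite{HK} and the t-stratifications of Halupczok \cite{Hal}. Such stratifications were applied to motivic Poincar\'e series in \cite{BWH}. There are two obstacles. The computation involves Euler characteristics of projectivized cones, and a homeomorphism does not respect the action of $\Cc^\times$. It also involves Galois-fixed points, which the map does not respect either. We overcome the first by the hard Lefschetz theorem and the second by a congruence between Euler characteristics.

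Section \ref{sec-prelim} fixes the setting and proves the lemma on cones. In Section \ref{sec-density} we construct a real-valued volume that computes the zeta function and the density. Section \ref{sec-strat} uses t-stratifications to control this volume and introduces the metric invariants of balls. Theorem \ref{thm-main} is proved in Section \ref{sec-proof}, and Section \ref{sec-appl} contains the application to equisingularity.

\section{Preliminaries}\label{sec-prelim}

\subsection{Valued fields and balls}
Let $\Kk=\Cc((t^\Rr))$ be the field of Hahn series. It is algebraically closed. We write $\ord$ for its valuation, $\Oo$ for its valuation ring, and $|a|=e^{-\ord a}$. The order of a vector is the minimum of the orders of its coordinates. The leading term map is $\rv:\Kk^\times\to\RV=\Cc^\times\times\Rr$.

Definable means definable in the language of valued fields. We use quantifier elimination and its usual consequences. The value group $\Gamma$ and the residue field are stably embedded, as a pure ordered $\Qq$-vector space and a pure field, and a definable map from a variety over the residue field to $\Gamma$ has finite image.

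For $x\in\Kk^n$ and $r\in\Rr$, the closed ball $B(x,r)$ and the open ball $B^\circ(x,r)$ of radius $r$ are defined by $\ord(y-x)\geq r$ and $\ord(y-x)>r$. The \emph{reduction} $\overline B$ of $B=B(x,r)$ is the set of open balls of radius $r$ in $B$. We identify it with $\Cc^n$ by $z\mapsto B^\circ(x+t^rz,r)$. Its topology does not depend on $x$.

A \emph{lattice} is a finitely generated subgroup $\Lambda\subseteq\Rr$ containing $\Zz$. For a tuple $w$ of real numbers, $\La w$ is the lattice generated by $\Lambda$ and $w$. The group $G_\Lambda=\operatorname{Hom}(\Rr/\Lambda,\Cc^\times)$ acts on $\Kk$ by $t^r\mapsto g(r)t^r$, with fixed field $K_\Lambda=\Cc((t^\Lambda))$. If $x\in K_\Lambda^n$, then $g$ acts on $\overline{B(x,r)}$ as multiplication by $g(r)$. A ball is \emph{$\Lambda$-rational} if it has a centre in $K_\Lambda^n$ and its radius is in $\Qq\Lambda$.

\subsection{Euler characteristics of cones}
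A real function $u$ on a complex variety is constructible if it has finitely many values and its level sets are Zariski constructible. We write $\int u\,d\chi$ for its integral against the Euler characteristic with compact supports. This integral satisfies Fubini's theorem. It vanishes if $u$ is invariant under a free action of $\Cc^\times$.

\begin{lemma}\label{cones}
Let $\psi$ be a homeomorphism of $\Cc^n$, and let $u,u'$ be constructible functions with $u=u'\circ\psi$.
\begin{enumerate}
\item We have $\int_{\Cc^n}u\,d\chi=\int_{\Cc^n}u'\,d\chi$.
\item If $u$ and $u'$ are invariant under multiplication by $\Cc^\times$, then $\int_{\Pp^{n-1}}u\,d\chi=\int_{\Pp^{n-1}}u'\,d\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Zariski and Euclidean closures of a constructible set agree. By taking closures and differences, we cut the level sets of $u$ into locally closed pieces, which $\psi$ maps onto the corresponding pieces for $u'$. This proves (1).

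Let $Z$ be an irreducible closed cone of dimension $m\geq1$. Let $\iota_Z(z)$ be the Euler characteristic of its local intersection cohomology at $z$, extended by zero outside $Z$. This function is constructible, invariant under $\Cc^\times$, and equal to $1$ on the smooth locus. Both $\iota_Z$ and $IH^*(Z)$ are topological invariants \cite{GM}.

Since $Z\setminus\{0\}$ is a $\Cc^\times$-bundle over $\Pp Z$, the integral of $\iota_Z$ over $\Pp^{n-1}$ is the Euler characteristic of $IH^*(\Pp Z)$. By the cone formula, the Gysin sequence and the hard Lefschetz theorem \cite{BBD}, the space $IH^i(Z)$ is zero for $i\geq m$, and is isomorphic to the primitive part of $IH^i(\Pp Z)$ for $i<m$. A primitive class of degree $i$ generates a Lefschetz string of length $m-i$. Hence
\begin{equation}\label{IH}
\int_{\Pp^{n-1}}\iota_Z\,d\chi=\sum_i(-1)^i(m-i)\dim IH^i(Z).
\end{equation}

We prove (2) by induction on the dimension $m$ of the closure of $\{u\neq0\}$. If $m\leq0$, both sides vanish. Otherwise let $Z_1,\dots,Z_l$ be the components of dimension $m$ of this closure, and let $n_i$ be the generic value of $u$ on $Z_i$. A homeomorphism of varieties respects irreducible components \cite[Lemma A.8]{GL}. So the sets $\psi(Z_i)$ are the corresponding components for $u'$, and they carry the same generic values. Apply the induction hypothesis to $u-\sum n_i\iota_{Z_i}$ and $u'-\sum n_i\iota_{\psi(Z_i)}$, and use \eqref{IH} for the terms subtracted.
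\end{proof}

\subsection{Recap on Hrushovski--Kazhdan integration}
A \emph{measured set} of dimension $d$ is a definable set $Y\subseteq\Kk^n$ of dimension at most $d$, together with a definable function $\omega:Y\to\Rr$. It carries the volume element $e^{-\omega}\max_{|J|=d}|dx_J|$. Subsets of dimension less than $d$ are neglected throughout. A definable bijection is \emph{measure preserving} if it respects the volume elements.

An \emph{$\RV$-object} of dimension $d$ consists of a definable set $R\subseteq\RV^m$, a definable finite-to-one map $f:R\to\RV^d$ and a definable function $\omega:R\to\Rr$. Its \emph{weight} is $\ell=\omega+\sum_i\ord f_i$. An isomorphism of $\RV$-objects is a definable bijection that preserves the weight. The \emph{lift} of the object is the set $\{(\xi,v)\in R\times(\Kk^\times)^d\mid\rv(v)=f(\xi)\}$, with volume element $e^{-\omega}|dv|$. We write $\RV^{>0}$ for the set of elements of positive order.

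\begin{theorem}[{\cite[Proposition 4.5 and Theorem 8.29]{HK}}]\label{HK}
Work over $K_\Lambda$, and let $Y$ be a measured set of dimension $d$.
\begin{enumerate}
\item There is a measure preserving bijection from $Y$ to the lift of an $\RV$-object $R$, called a \emph{normal form} of $Y$. It can be chosen so that a given definable map $Y\to\RV^{m'}$ factors through $R$.
\item Any two normal forms of $Y$ are connected by finitely many isomorphisms and exchanges
\[
A\sqcup(C\times\{1\})\longleftrightarrow A\sqcup(C\times\RV^{>0}),
\]
where $C$ has dimension $d-1$ and $(c,\xi)$ has weight $\ell(c)+\ord\xi$.
\end{enumerate}
\end{theorem}

\section{Local density}\label{sec-density}

\subsection{Integration on $\RV$}
Fix a lattice $\Lambda$. For $w\in\Rr^m$, put
\[
M_w=\{a\in\Zz^m\mid a\cdot w\in\Lambda\},\qquad
A_w=\{w'\in\Rr^m\mid a\cdot w'=a\cdot w\text{ for all }a\in M_w\}.
\]
Let $G_w\subseteq(\Cc^\times)^m$ be the common kernel of the characters in $M_w$. It is the image of $G_\Lambda$ under $g\mapsto(g(w_i))_i$. Thus $G_\Lambda$ acts on the torus $\ord^{-1}(w)\subseteq\RV^m$ through the free action of $G_w$ by translation.

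Only countably many affine spaces $A$ occur among the $A_w$. We call $w$ \emph{generic} in $A$ if $A_w=A$. Almost all points of $A$ are generic, and they all have the same $G_w$. The direction of $A$ is the Lie algebra of the maximal compact subgroup of $G_w$, through $w'\mapsto\exp(2\pi iw')$. The Haar probability measure of this subgroup therefore determines a Lebesgue measure on $A$. Let $\lambda_\Lambda$ be the sum of these measures over all $A$. For $m=1$, it is Lebesgue measure plus a mass $1/o(r)$ at each $r\in\Qq\Lambda$, where $o(r)$ is the order of $r$ in $\Rr/\Lambda$.

Let $R\subseteq\RV^m$ and $\ell:R\to\Rr$ be $K_\Lambda$-definable, and let $R_w=R\cap\ord^{-1}(w)$. We call $(R,\ell)$ \emph{proper} if $\ord(\{\ell\leq C\})$ is bounded for every $C$. In that case we put
\begin{equation}\label{RVint}
[R,\ell]_\Lambda=\int_{\Rr^m}\Bigl(\int_{R_w/G_w}e^{-\ell}\,d\chi\Bigr)\,d\lambda_\Lambda(w).
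\end{equation}

To see that this makes sense, use quantifier elimination. It gives a finite partition of $\Rr^m$ into relatively open polyhedra $P$, with integer slopes and constants in $\Lambda$, with the following property. For $w\in P$, the set $R_w\subseteq(\Cc^\times)^m$ is a fixed union of constructible pieces, and on each piece $\ell$ is a fixed affine function of $w$. So $(R_w,\ell)$ is invariant under $G_{w^0}$, where $w^0\in P$ is generic in the affine hull of $P$. If $w\in P$ is not generic, then $G_{w^0}/G_w$ has positive dimension and acts freely on $R_w/G_w$, so the inner integral vanishes. Hence \eqref{RVint} is a finite sum of Lebesgue integrals of exponentials over the polyhedra $P$. They converge because $(R,\ell)$ is proper.

\begin{proposition}[Fubini]\label{fubini}
Let $(R,\ell)$ be proper, with $R\subseteq\RV^m\times\RV^{m'}$. For $\xi\in\RV^m$ of order $w$, put $\varphi(\xi)=[R_\xi,\ell]_{\La w}$. Then $\varphi$ is constructible and $G_w$-invariant on each torus $\ord^{-1}(w)$. For every Borel set $\Omega\subseteq\Rr^m$, the part of \eqref{RVint} over $\Omega\times\Rr^{m'}$ equals
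\[
\int_\Omega\Bigl(\int_{\ord^{-1}(w)/G_w}\varphi\,d\chi\Bigr)\,d\lambda_\Lambda(w).
\]
\end{proposition}

\begin{proof}
Let $G'_{w'}$ be the group attached to $w'\in\Rr^{m'}$ and to the lattice $\La w$. There is an exact sequence
\[
1\to G'_{w'}\to G_{(w,w')}\to G_w\to1.
\]
The space $A_{(w,w')}$ projects onto $A_w$, and its fibre over $w$ is the space attached to $w'$ and $\La w$. Haar probability measures are multiplicative in exact sequences, so
\[
d\lambda_\Lambda(w,w')=d\lambda_{\La w}(w')\,d\lambda_\Lambda(w).
\]
The fibre of $R_{(w,w')}/G_{(w,w')}\to\ord^{-1}(w)/G_w$ over the class of $\xi$ is $(R_\xi)_{w'}/G'_{w'}$. Thus the Euler integral in \eqref{RVint} is an iterated one as well. Fix $w$. The description by polyhedra shows that $\varphi$ is a finite linear combination of $G_w$-invariant constructible functions of $\xi$, whose coefficients are integrals in $w'$. So the integral in $w'$ commutes with the Euler integral in $\xi$, and the formula follows.
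\end{proof}

\subsection{Euler volume}

\begin{lemma}\label{welldef}
If one normal form of a $K_\Lambda$-definable measured set is proper, then all of them are, and they give the same value of \eqref{RVint}.
\end{lemma}

\begin{proof}
We check the two operations in Theorem \ref{HK}(2). Let $h:R\to R'$ be an isomorphism. The order of $h(\xi)$ is given by one of finitely many affine functions of $\ord\xi$, and likewise for $h^{-1}$. So properness is preserved. Apply Proposition \ref{fubini} to the graph of $h$. Its fibre over a point $\xi$ of order $w$ is a single point, fixed by $G_{\La w}$. The group $G'_{w'}$ acts freely, so it is trivial, and $\varphi(\xi)=e^{-\ell(\xi)}$. The integral over the graph thus equals $[R,\ell]_\Lambda$, and by symmetry it equals $[R',\ell']_\Lambda$.

Each of $C\times\{1\}$ and $C\times\RV^{>0}$ is proper exactly when $C$ is. Over any lattice, $[\RV^{>0},\ord]=\int_0^\infty e^{-r}dr=1$. Proposition \ref{fubini} gives the equality of the integrals.
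\end{proof}

\begin{definition}
A measured set $Y$ as in Lemma \ref{welldef} is \emph{integrable}. The common value $\mu_\Lambda(Y)\in\Rr$ is its \emph{Euler volume} over $\Lambda$.
\end{definition}

The Euler volume is additive, and invariant under $K_\Lambda$-definable measure preserving bijections. A definable subset of an integrable set is integrable over any larger lattice over which it is defined. An open ball of radius $r\in\Qq\Lambda$ in $\Kk$ with a centre in $K_\Lambda$ has the normal form $\{\ord\xi>r\}$. So if $b$ is a $\Lambda$-rational open ball of radius $r$ in $\Kk^j$, then $b\times Y$ is integrable exactly when $Y$ is, and Proposition \ref{fubini} gives
\begin{equation}\label{product}
\mu_\Lambda(b\times Y)=e^{-jr}\mu_\Lambda(Y).
\end{equation}

We now decompose a set into spheres. Let $Y\subseteq\Kk^n$ be $K_\Lambda$-definable and integrable, of dimension $d\geq1$, and let $x\in K_\Lambda^n$. For $r\in\Rr$ and $z\in\Cc^n$, put
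\[
u_r(z)=\mu_{\La r}\bigl(Y\cap B^\circ(x+t^rz,r)\bigr),\qquad
V(r)=\begin{cases}\mu_\Lambda(Y\cap B^\circ(x,r))&\text{if }r\in\Qq\Lambda,\\ u_r(0)&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{spheres}
The function $u_r$ is constructible, and invariant under multiplication by $g(r)$ for $g\in G_\Lambda$. Put
\[
a(r)=\int_{\Pp^{n-1}}u_r\,d\chi\quad(r\notin\Qq\Lambda),\qquad
\sigma(r)=\frac1{o(r)^2}\int_{\Cc^n\setminus\{0\}}u_r\,d\chi\quad(r\in\Qq\Lambda),
\]
and $\sigma(r)=0$ for $r\notin\Qq\Lambda$. Then $a$ is integrable, $\sigma$ has finite support, and
\[
V(r)=\int_r^\infty a(r')\,dr'+\sum_{r'>r}\sigma(r').
\]
\end{proposition}

\begin{proof}
Cut $Y$ into finitely many pieces according to the set of indices $l$ for which $\ord(y_l-x_l)=\ord(y-x)$, and on each piece let $i$ be the first such index. The ball $B^\circ(y,\ord(y-x))$ is then described by $\rv(y_i-x_i)$ and by the nonzero residues of the quotients $(y_l-x_l)/(y_i-x_i)$. Choose a normal form $R$ that has these among its coordinates. The fibre of $R$ over their value at $x+t^rz$, for $z\neq0$, is a normal form of $Y\cap B^\circ(x+t^rz,r)$ over $K_{\La r}$.

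We claim that $V(r)$ is the part of \eqref{RVint} on which $\ord(y-x)>r$. This is clear for $r\in\Qq\Lambda$. If $r\notin\Qq\Lambda$, the condition cuts out an open part of each polyhedron. Since $\La r\cap\Qq\Lambda=\Lambda$, almost every point of a polyhedron has the same $M_w$ for the two lattices. This proves the claim.

Now apply Proposition \ref{fubini} to the chosen coordinates. For $r'\notin\Qq\Lambda$, the group acting on $z$ is $\Cc^\times$, and we get $a(r')\,dr'$. For $r'\in\Qq\Lambda$, it is cyclic of order $o(r')$, which gives one factor $1/o(r')$. The measure $\lambda_\Lambda$ gives the other. Finally, $\sigma(r')$ can be nonzero only if $\ord(y-x)$ is constant and equal to $r'$ on one of the finitely many polyhedra.
\end{proof}

In particular, $V$ is right continuous, tends to $0$ at $+\infty$, and has left limits $V(r-)=V(r)+\sigma(r)$. Thus
\begin{equation}\label{closed}
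V(r-)=\int_{\Cc^n}u_r\,d\chi\qquad\text{for }r\in\Lambda.
\end{equation}

\subsection{Zeta function and density}
Let $X$ and $\ida$ be as in the introduction, and fix a rational number $s\geq0$. We regard $X(\Oo)$ as a measured set of dimension $d$ with $\omega=s\ord\ida$. For a $\Lambda$-rational ball $b$, we write $\mu_\Lambda(b)$ for $\mu_\Lambda(X(\Oo)\cap b)$.

\begin{proposition}\label{zeta}
The set $X(\Oo)$ is integrable, and $\mu_\Zz(B^\circ(p,0))=Z_{X,p}(\ida;s)$.
\end{proposition}

\begin{proof}
Up to negligible sets, $\pi$ identifies $X(\Oo)$ with $\widetilde X(\Oo)$. Cut $\widetilde X$ into finitely many locally closed pieces $E\subseteq E_I^\circ$, compatibly with $\pi^{-1}(p)$. We may assume that there are \'etale coordinates near each piece, of which those indexed by $I$ define the divisors $E_i$ and the others do not vanish on $E$. By Hensel's lemma, the set of points that specialize into $E$ has the normal form $E\times(\RV^{>0})^I$, with weight $\sum_{i\in I}(\nu_i+N_is)\ord\xi_i$. This is proper, and its integral is $\chi(E)\prod_{i\in I}(\nu_i+N_is)^{-1}$.
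\end{proof}

For isolated singularities, a residue formula for the density is due to Ratajczak \cite{Rat2}. We need the following version for arbitrary singularities. Let $\idm$ be the ideal of $p$.

\begin{proposition}\label{residue}
We have $\chi\Theta_d(X,p)=\frac1d\lim_{s\to-d}(s+d)Z_{X,p}(\idm;s)$.
\end{proposition}

\begin{proof}
Take $p=0$ and put $\varepsilon_i=\nu_i-dN_i$. Near a point of $\pi^{-1}(p)$, one coordinate, say $x_1$, generates $\idm\Oo_{\widetilde X}$. Writing $x_l=x_1v_l$, we get $dx_l=x_1(dv_l+v_l\,dx_1/x_1)$. So each $dx_J/x_1^d$ is a sum of products of regular $1$-forms with at most one logarithmic $1$-form. The coefficients of these forms on a logarithmic volume form generate the ideal of $\sum\varepsilon_iE_i$. Hence $\varepsilon_i\geq0$. Such forms have no double residues, so two divisors with $\varepsilon_i=0$ do not meet. These divisors lie over $p$, since $N_i>0$ for them.

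The change of variables formula \cite{DL99,CL} gives
\[
\sum_{m\geq1}\theta_mU^m=\frac1{\eL^d-1}\sum_I[E_I^\circ\cap\pi^{-1}(p)]\prod_{i\in I}\frac{(\eL-1)\eL^{-\varepsilon_i}U^{N_i}}{1-\eL^{-\varepsilon_i}U^{N_i}}.
\]
If a product has no factor with $\varepsilon_i=0$, its coefficients tend to $0$. Otherwise it has exactly one such factor, and its coefficients converge along the residue classes modulo $N_i$. Taking means, we obtain
\[
\Theta_d(X,p)=\frac1{[\Pp^{d-1}]}\sum_{i:\,\varepsilon_i=0}\frac1{N_i}\sum_{I\ni i}[E_I^\circ]\prod_{l\in I\setminus\{i\}}\frac1{[\Pp^{\varepsilon_l-1}]}.
\]
Applying $\chi$ gives the stated limit.
\end{proof}

\section{Regular stratifications}\label{sec-strat}

We keep $X$, $\ida$ and $s$. Put $c(y)=\ord\ida(y)\in\Rr\cup\{\infty\}$ for $y\in X(\Oo)$, and $c(y)=*$ for the other points of $\Kk^n$.

\subsection{Central balls}
A \emph{risometry} is a bijection $h$ such that
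\[
\ord\bigl(h(y)-h(y')-(y-y')\bigr)>\ord(y-y')\qquad\text{for }y\neq y'.
\]
It preserves distances and induces translations on reductions.

\begin{theorem}[Halupczok \cite{Hal}]\label{tstrat}
There is a partition $\Kk^n=S_0\sqcup\dots\sqcup S_n$, definable over $\Cc$, with $\dim S_i\leq i$ and the following properties. Let $b$ be a ball, and let $j=j(b)$ be the least index such that $S_j$ meets $b$.
\begin{enumerate}
\item There are a subspace $W\subseteq\Cc^n$ of dimension $j$ and a definable risometry $h:b\to b$ such that $c\circ h$ and the sets $h^{-1}(S_i)$ are invariant under the translations by $W\otimes\Kk$ that preserve $b$. Order the coordinates so that $W$ projects isomorphically onto the first $j$, and write $b=b^1\times b^2$ accordingly. Then $h$ can be chosen to preserve each \emph{slice} $\{q\}\times b^2$.
\item If $b$ is $\Lambda$-rational, there is a $K_\Lambda$-definable family of risometries between the slices that respect $c$ and the $S_i$.
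\end{enumerate}
\end{theorem}

Part (1) is the existence of a t-stratification reflecting $c$. Part (2) is \cite[Proposition 3.19]{Hal} applied to the slices, which are t-stratified and pairwise risometric.

The set $h^{-1}(S_j\cap b)$ is a union of finitely many parallel planes. Their number $m(b)$ is the cardinality of a slice of $S_j$, and it is bounded by an integer $M$ independent of $b$. The space $W$ consists of the leading terms of differences of nearby points of $S_j$. So it is shared by all balls in $b$ that meet $S_j$, and we fix the order of the coordinates once for each $W$.

If $j>d$, then $X(\Oo)\cap b$ is empty, for dimension reasons. If $j=d$, it is contained in $S_d$, because $S_d\cap b$ is closed and every other point of $b$ lies in a ball with $j>d$.

Suppose now that $b$ is open, of radius $r_0$. A ball in $b$ is \emph{central} if it contains a whole slice of $S_j\cap b$. Let $\rho>r_0$ be the least order of a difference of two points in such a slice, with $\rho=\infty$ if $m(b)=1$. A ball of radius $r$ in $b$ that meets $S_j$ is central exactly when it is open with $r<\rho$ or closed with $r\leq\rho$. Conjugating translations by $h$, we obtain risometries of $b$ that preserve $c$ and the $S_i$. They have two properties:
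\begin{itemize}
\item[(T1)] they act transitively on the central open balls of a given radius, and on the central closed balls of a given radius;
\item[(T2)] for every closed ball $B\subseteq b$, they realize all translations of $\overline B$ by $W$.
\end{itemize}

Suppose moreover that $b$ is $\Lambda$-rational. Then $\rho\in\Qq\Lambda\cup\{\infty\}$. Choose $q_0\in b^1\cap K_\Lambda^j$, and let $x$ be the barycentre of the slice of $S_j\cap b$ over $q_0$. It is fixed by $G_\Lambda$, so $x\in K_\Lambda^n$. We call $x$ a \emph{base point} of $b$. As the residue characteristic is zero, $x$ lies in every ball that contains this slice. For $r_0<r<\rho$, the central balls in $\overline{B(x,r)}=\Cc^n$ thus form the linear subspace $W$. Let $u_r$ and $V$ be attached to $X(\Oo)$ and $x$ as in Proposition \ref{spheres}.

\begin{lemma}\label{central}
With this notation:
\begin{enumerate}
\item For $r_0<r<\rho$, the function $u_r$ is constant on $W$.
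\item If $m(b)=1$ and $j<d$, then $e^{jr}V(r)\to0$ as $r\to\infty$.
\item If $m(b)=1$, $j\geq d$ and $r\geq r_0$, then $V(r)=e^{-dr-s\gamma}$ if $c$ takes a real value $\gamma$ on $b$, and $V(r)=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $j\leq d$. Let $X_0$ be the slice of $X(\Oo)\cap b$ over $q_0$, viewed as a measured set of dimension $d-j$. Theorem \ref{tstrat}(2) gives a $K_\Lambda$-definable bijection $X(\Oo)\cap b\to b^1\times X_0$ over $b^1$, which preserves $c$ and is a risometry on each slice.

This bijection is measure preserving. Indeed, a definable risometry is generically differentiable, with isometric differential, so it preserves the volume elements of the slices. By Theorem \ref{tstrat}(1), a point of $X(\Oo)\cap b$ can be moved within $X$ to any other slice by a vector of the same size as its projection to $\Kk^j$. Hence, at a generic point, this projection maps the unit ball of the tangent space onto $\Oo^j$. So the volume element of $X$ is the product of $|dq|$ and that of the slices.

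The bijection maps a central open ball $b_1$ of radius $r$ to the product of a ball of radius $r$ in $b^1$ with $X_0\cap B^\circ(x,r)$. If $b_1$ is $\Lambda'$-rational for a lattice $\Lambda'\supseteq\Lambda$, then \eqref{product} gives
\[
\mu_{\Lambda'}(b_1)=e^{-jr}\mu_{\Lambda'}\bigl(X_0\cap B^\circ(x,r)\bigr).
\]
This proves (1). For (2), apply Proposition \ref{spheres} to $X_0$. In case (3), $X_0$ is empty or equal to $\{x\}$. The function $c$ is then constant on $X(\Oo)\cap b$, and finite there since $\{c=\infty\}$ has dimension less than $d$.
\end{proof}

\subsection{Metric invariants of balls}
The stratification is not preserved by bi-Lipschitz maps. We therefore compare balls through a back-and-forth relation that does not mention it. The next definition makes sense in any algebraically closed, nontrivially valued extension of $\Cc$ with residue field $\Cc$.

\begin{definition}\label{equiv}
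We define equivalence relations $\sim_k$ between balls of the same radius by induction on $k$.
\begin{itemize}
\item For open balls, $b\sim_0b'$ if $c(b)=c(b')$.
\item For closed balls, $B\sim_kB'$ if there is a homeomorphism $\psi:\overline B\to\overline{B'}$ such that $z\sim_k\psi(z)$ for every open ball $z\in\overline B$.
\item For open balls of radius $r_0$, $b\sim_{k+1}b'$ if $b\sim_kb'$ and, for every point $y$ of either ball, the other contains a point $y'$ such that
\[
B(y,r)\sim_kB(y',r)\quad\text{and}\quad B^\circ(y,r)\sim_kB^\circ(y',r)\qquad\text{for all }r>r_0.
\]
\end{itemize}
\end{definition}

Suppose that a bijection between two open balls preserves distances and $c$, and induces homeomorphisms between the reductions of all closed balls inside them. By induction on $k$, it sends every ball to a $\sim_k$-equivalent one. This applies to the risometries in (T1) and (T2).

\begin{lemma}\label{definable}
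The classes of $\sim_k$ are the fibres of a map $F_k$, definable over $\Cc$, from the set of balls to the product of a power of $\Gamma$ with a finite set. The same formulas define $F_k$ in all the fields considered.
\end{lemma}

\begin{proof}
Call such a product a $\Gamma$-sort. By stable embeddedness, a definable family of subsets of a $\Gamma$-sort has canonical parameters in a $\Gamma$-sort. This gives $F_0$ on open balls. Suppose that $F_k$ is known on all balls. To a point $y$ of an open ball $b$ of radius $r_0$, attach the canonical parameter of the graph of
\[
r\mapsto\bigl(F_k(B(y,r)),F_k(B^\circ(y,r))\bigr),\qquad r>r_0.
\]
The canonical parameter of the set of all these, together with $F_k(b)$, defines $F_{k+1}(b)$.

It remains to pass from open balls to closed balls. The map $F_k$ takes finitely many values on each $\overline B$, and by compactness their number is bounded. Order them lexicographically. Their fibres form an ordered constructible partition of $\overline B\simeq\Cc^n$. By stable embeddedness and compactness, all these partitions belong to one constructible family over $\Cc$. By generic topological triviality \cite[Corollaire 5.1]{Ver} and Noetherian induction, this family has finitely many homeomorphism types, and each type occurs on a constructible set of parameters. Let $F_k(B)$ consist of the list of values and this type.
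\end{proof}

In particular, each class of $\sim_k$ meets a reduction in a constructible set, and the classes are stable under $G_\Lambda$.

\begin{proposition}\label{lipschitz}
Let $p,p'\in X$, and let $\phi:(X,p)\to(X,p')$ be a bi-Lipschitz homeomorphism of germs with $C^{-1}|\ida|\leq|\ida|\circ\phi\leq C|\ida|$. Suppose that $\phi$ extends to a bi-Lipschitz homeomorphism $\Phi$ of $\Cc^n$. Then $B^\circ(p,0)\sim_kB^\circ(p',0)$ in $\Kk^n$ for every $k$.
\end{proposition}

\begin{proof}
Let ${}^*\Cc$ be a nonprincipal ultrapower of $\Cc$ over $\mathbb N$, valued by the ring of bounded elements. Its residue field is $\Cc$. The extension of $\Phi$ maps the ball of points infinitely close to $p$ onto that of $p'$, and preserves valuative distances and $c$. On the reduction of a closed ball $B(x,\ord\epsilon)$, it induces the map sending $z$ to the standard part of $(\Phi(x+\epsilon z)-\Phi(x))/\epsilon$. This map is Lipschitz, and $\Phi^{-1}$ induces a Lipschitz inverse. So the two balls are $\sim_k$-equivalent over ${}^*\Cc$. By Lemma \ref{definable}, this is a first order statement with parameters in $\Cc$. By quantifier elimination it also holds in $\Kk$.
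\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

The main step is the following result.

\begin{theorem}\label{thm-balls}
There is an integer $k$ such that, for every lattice $\Lambda$ and all $\Lambda$-rational open balls $b\sim_kb'$, we have $\mu_\Lambda(b)=\mu_\Lambda(b')$.
\end{theorem}

\subsection{The induction}
For an open ball $b$, put $\kappa(b)=(n-j(b))M+m(b)$. This takes finitely many values. An open ball $b_1\subseteq b$ satisfies $\kappa(b_1)\leq\kappa(b)$, with equality exactly when it is central. We argue by induction on $\kappa(b)+\kappa(b')$. Assume that $k$ works, over all lattices, for the pairs where this sum is less than $\kappa_0$. It is enough to show that $k+2$ works when the sum equals $\kappa_0$.

So let $b\sim_{k+2}b'$ be $\Lambda$-rational, of radius $r_0$, with $\kappa(b)+\kappa(b')=\kappa_0$. Choose base points $x$ and $x'$. We use the notation $j,W,\rho,u_r,V,a,\sigma$ for $b$ and $x$, and add primes for $b'$ and $x'$. By symmetry, assume that $j\leq j'$. Put
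\[
B_r=B(x,r),\quad b_r=B^\circ(x,r),\quad B'_r=B(x',r),\quad b'_r=B^\circ(x',r),
\]
and $D=V-V'$. We must prove that $D(r_0)=0$.

\subsection{Comparison of two closed balls}

\begin{lemma}\label{step}
Let $r$ be a real number with $r_0<r\leq\min(\rho,\rho')$ and $B_r\sim_kB'_r$. Put $\delta(r)=u_r(0)-u'_r(0)$ if $r<\min(\rho,\rho')$ and $b_r\sim_kb'_r$, and $\delta(r)=0$ otherwise.
\begin{enumerate}
\item We have $\int_{\Cc^n}(u_r-u'_r)\,d\chi=\delta(r)$.
\item If $b_r\sim_kb'_r$, then $\sigma(r)=\sigma'(r)$. If moreover $r\notin\Qq\Lambda$, then $\delta(r)=D(r)$ and $a(r)-a'(r)=jD(r)$.
\item If some non-central ball in $\overline{B'_r}$ is $\sim_k$-equivalent to $b_r$, then $\delta(r)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi:\overline{B_r}\to\overline{B'_r}$ be as in Definition \ref{equiv}. The induction hypothesis over the lattice $\La r$ gives
\begin{equation}\label{star}
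u_r(z)=u'_r(z')\quad\text{whenever $z\sim_kz'$ and $z,z'$ are not both central.}
\end{equation}
We claim that
\begin{equation}\label{claim}
u_r-\delta(r)\mathbf 1_W=u'_r\circ\psi.
\end{equation}
If $r=\min(\rho,\rho')$, one of the two reductions has no central ball. If $r<\min(\rho,\rho')$ and $b_r\not\sim_kb'_r$, then by (T1) no central ball of one is equivalent to a central ball of the other. In both cases \eqref{claim} follows from \eqref{star}.

In the remaining case, the central balls form the subspaces $W$ and $W'$, and they all belong to one class of $\sim_k$. Let $T\supseteq W$ and $T'=\psi(T)\supseteq W'$ be the loci of this class. Outside $T$, \eqref{claim} follows from \eqref{star}. By Lemma \ref{central}(1), $u_r$ is constant on $W$ and $u'_r$ is constant on $W'$.

If $T'=W'$, then $u_r=u'_r(0)$ on $T\setminus W$ by \eqref{star}, and \eqref{claim} holds.

If $T'\neq W'$, then $T\neq W$. Otherwise $T'$ would be homeomorphic to $\Cc^j$ and would contain the closed subset $W'\simeq\Cc^{j'}$ with $j'\geq j$. Invariance of domain would then force $T'=W'$. For any $z\in T\setminus W$ and $z'\in T'\setminus W'$, \eqref{star} gives
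\[
u_r(0)=u'_r(z')=u_r(z)=u'_r(0).
\]
So $\delta(r)=0$, and the two functions take the same constant value on $T$ and $T'$. This completes the proof of \eqref{claim} and proves (3).

Since $\chi(W)=1$, part (1) follows from \eqref{claim} and Lemma \ref{cones}(1). Suppose that $b_r\sim_kb'_r$. Then $u_r(0)-u'_r(0)=\delta(r)$, by definition if $r<\min(\rho,\rho')$ and by \eqref{star} otherwise. Subtracting this from (1) gives $\sigma(r)=\sigma'(r)$. If $r\notin\Qq\Lambda$, then $u_r(0)-u'_r(0)=D(r)$, and the functions $u_r-\delta(r)\mathbf 1_W$ and $u'_r$ are invariant under $\Cc^\times$. Lemma \ref{cones}(2) gives $a(r)-a'(r)=\chi(\Pp W)\delta(r)=jD(r)$.
\end{proof}

\subsection{End of the induction}
Since $b\sim_{k+2}b'$, there is a point $y\in b'$ with
\begin{equation}\label{path}
B_r\sim_{k+1}B(y,r)\quad\text{and}\quad b_r\sim_{k+1}B^\circ(y,r)\qquad\text{for all }r>r_0.
\end{equation}
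Let $r^*\in(r_0,\infty]$ be the largest order of a difference between $y$ and a point of $S_{j'}\cap b'$. It is attained, since this set is risometric to a finite union of planes. Put $r_1=\min(\rho,\rho',r^*)>r_0$.

For real $r$ with $r_0<r\leq r_1$, the ball $B(y,r)$ is central in $b'$. If $r<r_1$, so is $B^\circ(y,r)$. By (T1) and \eqref{path},
\[
B_r\sim_{k+1}B'_r\quad(r_0<r\leq r_1),\qquad b_r\sim_{k+1}b'_r\quad(r_0<r<r_1).
\]
By Proposition \ref{spheres} and Lemma \ref{step}(2), the function $D$ is locally absolutely continuous on $[r_0,r_1)$, with derivative $-jD$ almost everywhere. Hence
\begin{equation}\label{ode}
D(r)=e^{-j(r-r_0)}D(r_0)\qquad\text{for }r_0\leq r<r_1.
\end{equation}
If $r_1$ is finite, it is therefore enough to show that $D(r_1-)=0$. There are three cases.

\medskip
\noindent{\bf Case 1:} $r_1=\infty$. Then $m(b)=m(b')=1$. If $j<d$, Lemma \ref{central} and the inequality $j\leq j'$ show that $e^{jr}D(r)\to0$, so $D(r_0)=0$ by \eqref{ode}. If $j\geq d$, then $V(r_0)=V'(r_0)$ by Lemma \ref{central}(3), because $c(b)=c(b')$.

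\medskip
\noindent{\bf Case 2:} $r_1\in\Lambda$. By \eqref{closed} and Lemma \ref{step}(1), we have $D(r_1-)=\delta(r_1)$. This is zero by definition if $r_1=\min(\rho,\rho')$. Otherwise $r_1=r^*$, and $B^\circ(y,r_1)$ does not meet $S_{j'}$. By (T1), a risometry that preserves $c$ and the strata maps $B(y,r_1)$ onto $B'_{r_1}$. It sends $B^\circ(y,r_1)$ to a non-central ball, which is equivalent to $b_{r_1}$ by \eqref{path}. So $\delta(r_1)=0$ by Lemma \ref{step}(3).

\medskip
\noindent{\bf Case 3:} $r_1\in\Rr\setminus\Lambda$. For some prime $l$, the scalars $g(r_1)$ with $g\in G_\Lambda$ include the $l$-th roots of unity. These act freely outside the origin of $\overline{B_{r_1}}$ and of $\overline{B'_{r_1}}$, and they preserve each class of $\sim_{k+1}$. In each reduction, the class of the origin is thus the only one whose Euler characteristic is not divisible by $l$. Since $B_{r_1}\sim_{k+1}B'_{r_1}$, Lemma \ref{cones}(1) gives
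\begin{equation}\label{centres}
b_{r_1}\sim_{k+1}b'_{r_1}.
\end{equation}
By Lemma \ref{step}(2), we have $\sigma(r_1)=\sigma'(r_1)$, so $D(r_1-)=D(r_1)$.

If $r_1=\min(\rho,\rho')$, the balls $b_{r_1}$ and $b'_{r_1}$ are $\Lambda$-rational and not both central. The induction hypothesis over $\Lambda$ gives $D(r_1)=0$.

Otherwise $r_1=r^*<\min(\rho,\rho')$. By \eqref{centres}, there is a point $y'\in b'_{r_1}$ whose balls of every radius $r>r_1$ are $\sim_k$-equivalent to those of $x$. Let $r\notin\Qq\Lambda$ satisfy
\[
r_1<r<\min\bigl(\rho,\rho',\ord(y'-x')\bigr).
\]
Then $B_r\sim_kB'_r$ and $b_r\sim_kb'_r$. By \eqref{path}, we also have $B'_r\sim_kB(y,r)$. The ball $B(y,r)$ lies in $B^\circ(y,r^*)$, and $j(B^\circ(y,r^*))>j'$. Applying (T2) to the latter ball, we see that every class of $\sim_k$ in $\overline{B(y,r)}$ is a union of affine planes of dimension greater than $j'$. So the class of $b_r$ in $\overline{B'_r}$ contains a homeomorphic copy of $\Cc^{j'+1}$, and it is not contained in $W'$. Parts (2) and (3) of Lemma \ref{step} give $D(r)=\delta(r)=0$. Letting $r$ decrease to $r_1$, we get $D(r_1)=0$ by right continuity.

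\medskip
In all cases $D(r_0)=0$. This proves Theorem \ref{thm-balls}.\qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The two germs are homeomorphic, so they have the same dimension. Embed $X$ and $X'$ disjointly in one affine space by affine linear maps. Replacing them by their union, we may assume that $X=X'\subseteq\Cc^n$ and $\ida=\ida'$.

We make $\phi$ ambient by the usual doubling argument, as in \cite{Sam}. Extend representatives of $\phi$ and $\phi^{-1}$ to Lipschitz maps $\phi_1,\phi_2:\Cc^n\to\Cc^n$, one real coordinate at a time. The map
\[
(z,z')\mapsto\bigl(z'+\phi_1(z),\;z-\phi_2(z'+\phi_1(z))\bigr)
\]
is a bi-Lipschitz homeomorphism of $\Cc^{2n}$. It sends $(z,0)$ to $(\phi(z),0)$ for $z\in X$ near $p$. So, after replacing $X$ by $X\times\{0\}$, Proposition \ref{lipschitz} applies.

For each rational $s\geq0$, Theorem \ref{thm-balls} gives $\mu_\Zz(B^\circ(p,0))=\mu_\Zz(B^\circ(p',0))$. By Proposition \ref{zeta}, the two zeta functions agree at all these $s$. They are rational functions, so they are equal.
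\end{proof}

Corollary \ref{cor-zeta} is the case $X=X'=\Cc^n$. The maximal ideals of $p$ and $p'$ always satisfy the hypothesis of Theorem \ref{thm-main}, so Theorem \ref{thm-density} follows from Proposition \ref{residue}.

\section{Application to equisingularity}\label{sec-appl}

\subsection{Lipschitz strata}
Mostowski \cite{Mos} proved that complex varieties have Lipschitz stratifications, and that they are locally bi-Lipschitz trivial along the strata of any such stratification. We obtain the following counterpart of the theorems of Hironaka and Comte.

\begin{corollary}
The functions $p\mapsto Z_{X,p}(\idm_p;s)$ and $p\mapsto\chi\Theta_d(X,p)$ are constant on each connected stratum of every Lipschitz stratification of $X$.
\end{corollary}

\subsection{Whitney equisingularity}
We use a family of Brian\c con and Henry \cite{BH}:
\[
X_\tau=\{z^3+\tau x^4z+x^6+y^6=0\}\subseteq\Cc^3.
\]

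\begin{proposition}\label{whitney}
This family is Whitney equisingular for small $\tau$. We have $\chi\Theta_2(X_0,0)=-5$, and $\chi\Theta_2(X_\tau,0)=-6$ for small $\tau\neq0$.
\end{proposition}

\begin{proof}
The equation is homogeneous for the weights $(1,1,2)$. The Milnor numbers of the surface and of its generic sections by a plane and a line are $50$, $10$ and $2$ for all small $\tau$. So the Whitney conditions hold by Teissier's theorem \cite{Tei}.

The weighted blow-up of the origin is smooth. Its exceptional curve $E$ is a triple cover of $\Pp^1$ with discriminant $4\tau^3x^{12}+27(x^6+y^6)^2$. For $\tau=0$ there are $6$ ramification points of index $3$. For small $\tau\neq0$ there are $12$, of index $2$. In both cases $\chi(E)=-6$.

Near a point of index $k$, choose coordinates $(v,v')$ with $E=\{v=0\}$. Up to exchanging $x$ and $y$, the blow-up map is $(v,v\eta(v'),v^2\zeta(v'))$, where $(\eta,\zeta)$ is an immersion and the derivative of $\eta$ vanishes to order $k-1$. The ideal $\idm$ becomes $(v)$, and the Jacobian ideal becomes $v\cdot(v,v'^{\,k-1})$. As in the proof of Proposition \ref{zeta}, the unramified points contribute their Euler characteristic times $1/(s+2)$ to $Z_{X_\tau,0}(\idm;s)$. A point of index $k$ contributes
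\[
\int_0^\infty\!\!\int_0^\infty e^{-(s+2)w-w'-\min(w,(k-1)w')}\,dw'\,dw.
\]
The residue of this at $s=-2$ is $\int_0^\infty e^{-kw'}dw'=1/k$. By Proposition \ref{residue},
\[
\chi\Theta_2(X_\tau,0)=\tfrac12\Bigl(\chi(E)-\sum\bigl(1-\tfrac1k\bigr)\Bigr),
\]
where the sum runs over the ramification points. This gives $\frac12(-6-4)$ and $\frac12(-6-6)$.
\end{proof}

\begin{remark}
The two densities therefore respond to different kinds of equisingularity. In Proposition \ref{whitney}, the multiplicity is constant and $\chi\Theta$ jumps. In \cite{BFSV}, the bi-Lipschitz equivalent germs are cones over different embeddings of $\Pp^1\times\Pp^1$. Their multiplicities differ, and $\chi\Theta_3=4/3$ for all of them.

Theorem \ref{thm-density} fails for the inner metric: a cusp and a line are inner bi-Lipschitz equivalent, and have densities $1/2$ and $1$. It also fails for the motivic class itself, as cones over non-isogenous plane cubics show. We have treated only algebraic germs, and we do not know whether the virtual Poincar\'e realization of the density is a bi-Lipschitz invariant.
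\end{remark}

\begin{thebibliography}{99}

\bibitem{ACLM} E.~Artal Bartolo, P.~Cassou-Nogu\`es, I.~Luengo, and A.~Melle Hern\'andez. The Denef--Loeser zeta function is not a topological invariant. {\em J. London Math. Soc. (2)}, 65:45--54, 2002.

\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. {\em Ast\'erisque}, 100, 1982.

\bibitem{BFSV} L.~Birbrair, A.~Fernandes, J.~E. Sampaio, and M.~Verbitsky. Multiplicity of singularities is not a bi-Lipschitz invariant. {\em Math. Ann.}, 377:115--121, 2020.

\bibitem{BWH} D.~Bradley-Williams and I.~Halupczok. Riso-stratifications and a tree invariant. arXiv:2206.03438.

\bibitem{BH} J.~Brian\c con and J.-P. Henry. \'Equisingularit\'e g\'en\'erique des familles de surfaces \`a singularit\'e isol\'ee. {\em Bull. Soc. Math. France}, 108:259--281, 1980.

\bibitem{CCL} R.~Cluckers, G.~Comte, and F.~Loeser. Local metric properties and regular stratifications of $p$-adic definable sets. {\em Comment. Math. Helv.}, 87:963--1009, 2012.

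\bibitem{CL} R.~Cluckers and F.~Loeser. Constructible motivic functions and motivic integration. {\em Invent. Math.}, 173:23--121, 2008.

\bibitem{Com} G.~Comte. \'Equisingularit\'e r\'eelle: nombres de Lelong et images polaires. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 33:757--788, 2000.

\bibitem{DL92} J.~Denef and F.~Loeser. Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques. {\em J. Amer. Math. Soc.}, 5:705--720, 1992.

\bibitem{DL99} J.~Denef and F.~Loeser. Germs of arcs on singular algebraic varieties and motivic integration. {\em Invent. Math.}, 135:201--232, 1999.

\bibitem{Dra} R.~N. Draper. Intersection theory in analytic geometry. {\em Math. Ann.}, 180:175--204, 1969.

\bibitem{FS} A.~Fernandes and J.~E. Sampaio. Multiplicity of analytic hypersurface singularities under bi-Lipschitz homeomorphisms. {\em J. Topol.}, 9:927--933, 2016.

\bibitem{For} A.~Forey. Motivic local density. arXiv:1512.00420.

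\bibitem{GL} Y.-N. Gau and J.~Lipman. Differential invariance of multiplicity on analytic varieties. {\em Invent. Math.}, 73:165--188, 1983.

\bibitem{GM} M.~Goresky and R.~MacPherson. Intersection homology II. {\em Invent. Math.}, 72:77--129, 1983.

\bibitem{Hal} I.~Halupczok. Non-Archimedean Whitney stratifications. {\em Proc. Lond. Math. Soc. (3)}, 109:1304--1362, 2014.

\bibitem{Hir} H.~Hironaka. Normal cones in analytic Whitney stratifications. {\em Publ. Math. IH\'ES}, 36:127--138, 1969.

\bibitem{HK} E.~Hrushovski and D.~Kazhdan. Integration in valued fields. In {\em Algebraic geometry and number theory}, Progr. Math. 253, pages 261--405. Birkh\"auser, 2006.

\bibitem{KR} K.~Kurdyka and G.~Raby. Densit\'e des ensembles sous-analytiques. {\em Ann. Inst. Fourier}, 39:753--771, 1989.

\bibitem{Lel} P.~Lelong. Int\'egration sur un ensemble analytique complexe. {\em Bull. Soc. Math. France}, 85:239--262, 1957.

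\bibitem{Mos} T.~Mostowski. Lipschitz equisingularity. {\em Dissertationes Math.}, 243, 1985.

\bibitem{NP} W.~D. Neumann and A.~Pichon. Lipschitz geometry of complex surfaces: analytic invariants and equisingularity. arXiv:1211.4897.

\bibitem{Rat1} S.~Ratajczak. Motivic local density of isolated surface singularities. arXiv:2603.26391.

\bibitem{Rat2} S.~Ratajczak. Motivic local density of isolated singularities of algebraic varieties. arXiv:2610.32416.

\bibitem{Sam} J.~E. Sampaio. Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones. {\em Selecta Math. (N.S.)}, 22:553--559, 2016.

\bibitem{Tei} B.~Teissier. Cycles \'evanescents, sections planes et conditions de Whitney. {\em Ast\'erisque}, 7--8:285--362, 1973.

\bibitem{Thie} P.~R. Thie. The Lelong number of a point of a complex analytic set. {\em Math. Ann.}, 172:269--312, 1967.

\bibitem{Val} G.~Valette. The link of the germ of a semi-algebraic metric space. {\em Proc. Amer. Math. Soc.}, 135:3083--3090, 2007.

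\bibitem{Ver} J.-L. Verdier. Stratifications de Whitney et th\'eor\`eme de Bertini--Sard. {\em Invent. Math.}, 36:295--312, 1976.

\end{thebibliography}

\end{document}
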